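# Keisler's order is non-linear above every low theory, and is not absolute

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that $\mathcal P(\omega)/\mathrm{fin}$ embeds into every interval of Keisler's order whose lower end is low and whose upper end is not. In particular, there is no maximal low theory. We also attach a supersimple theory to each $F_\sigma$ set of reals. Under GCH this embeds the inclusion order of all $F_\sigma$ sets into Keisler's order, which is then not analytic. If there are no nowhere dense ultrafilters, the same theories are all equivalent to the random graph. Thus there are two decidable theories whose comparability is independent of ZFC.

## 1. Introduction

Theories are complete and countable. A regular ultrafilter $\mathcal U$ on $\lambda$ *saturates* $T$ if $M^\lambda/\mathcal U$ is $\lambda^+$-saturated for some, equivalently every, $M\models T$. We write $T\trianglelefteq T'$ if every regular ultrafilter that saturates $T'$ saturates $T$ [3]. The theory of the random graph is $T_{rg}$.

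A theory is *low* if it is simple and for each $\varphi(x,y)$ there is $k$ such that, along any indiscernible sequence, $\{\varphi(x,b_i):i<\omega\}$ is consistent or $k$-inconsistent.

**Previous results.** Assuming a supercompact cardinal, Ulrich [13] and, independently, Malliaris and Shelah showed that $\trianglelefteq$ is not linear. Malliaris and Shelah then proved non-linearity in ZFC [8]. The strongest non-linearity theorem I know is their embedding of $\mathcal P(\omega)/\mathrm{fin}$ into a particular family of simple rank one theories [9]. They later showed that those theories are incomparable with the simple clique-free hypergraph theories $T_{n,k}$ [10]. Ulrich proved that the low theories form an initial segment of $\trianglelefteq$ [14]. Whether $\trianglelefteq$ is absolute is recorded as open in [7], alongside linearity, and I know of no later solution.

**New results.** The first theorem extends the embedding theorem of [9] to the region above an arbitrary low theory.

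**Theorem A (ZFC).** For every low theory $T$ there are low theories $T^X\trianglerighteq T$, for $X\subseteq\omega$, such that:

1. $T^X\trianglelefteq T^Y$ if and only if $X\setminus Y$ is finite;
2. $T^X\trianglelefteq T'$ whenever $T\trianglelefteq T'$ and $T'$ is not low.

So every low theory has continuum many pairwise incomparable low theories above it, and none is maximal among low theories.

The second theorem embeds a more complicated order. Let (H) be the following consequence of GCH:

> (H) $\mathfrak c$ is regular, $2^{\mathfrak c}=\mathfrak c^+$, and the reals are not a union of fewer than $\mathfrak c$ null sets.

A nonprincipal ultrafilter on $\omega$ is *nowhere dense* if every $f:\omega\to2^\omega$ maps some member of it to a nowhere dense set. Shelah [12] showed by forcing that there may be no such ultrafilters.

**Theorem B.** There are supersimple low theories $T_F$, for $F_\sigma$ sets $F\subseteq2^\omega$, with $T_\emptyset=T_{rg}$, such that:

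1. If $F\subseteq F'$, then $T_F\trianglelefteq T_{F'}$.
2. Under (H), $T_F\trianglelefteq T_{F'}$ if and only if $F\subseteq F'$.
3. If there are no nowhere dense ultrafilters, every $T_F$ is equivalent to $T_{rg}$.

The order in (2) contains $\mathcal P(\omega)/\mathrm{fin}$, via $X\mapsto\{Y:Y\subseteq^*X\}$. Part (3) shows that, for this family, (2) needs some hypothesis beyond ZFC.

**Corollary C.**

1. If ZFC is consistent, there are two decidable theories whose comparability in Keisler's order is independent of ZFC. Moreover, no $\Sigma^1_2$ or $\Pi^1_2$ formula defines the class of $T_{rg}$ provably in ZFC.
2. Under (H), Keisler's order is not analytic, and hence not Borel.

I do not decide whether the particular pair of theories in [13] is incomparable in ZFC.

**Borrowed ideas.** We use separation of variables [6] and the method of building an algebra together with an ultrafilter [9]. The theories in §4 are variants of those in [8, 9]. Forcing iterations were applied to Keisler's order in [15]. The norms in §6 are of the kind used in creature forcing [11].

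## 2. Ultrapowers

Let $\mathcal U$ be a regular ultrafilter on $\lambda$, and write ${}^*W=W^\lambda/\mathcal U$. *Small* means of size at most $\lambda$. By regularity, every small subset of ${}^*W$ lies in a hyperfinite set. For compact metrizable $W$, the standard part map is $\mathrm{st}:{}^*W\to W$. Brackets $[\cdots]$ denote the set of indices, or the event, on which a statement holds.

Say that $\mathcal U$ has **Sep** if any two disjoint small subsets of any ${}^*W$ are separated by an internal set.

**Lemma 2.1.** $\mathcal U$ saturates $T_{rg}$ if and only if it has Sep. In that case every small set of nonstandard integers has a nonstandard lower bound.

*Proof.* Sep and the transferred extension axioms realize every nonalgebraic type over a small set in the ultrapower of the random graph. Conversely, any hyperfinite set injects internally into that ultrapower, where the neighbourhood of a suitable vertex separates the two given sets.

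For the last statement, take an internal set containing $\omega$ and missing the given integers. Its least non-member is the required bound. ∎

Together with overspill, this has a consequence that we use repeatedly. Assume Sep, and let $A$ be a small subset of ${}^*\prod_l W_l$, with each $W_l$ finite. Then there is a nonstandard $d$ such that every $a\in A$ agrees with ${}^*(\mathrm{st}\,a)$ below $d$.

**Fact 2.2.**

(a) $T_{rg}$ is below every unstable theory [5]. Stable theories are low [1].

(b) If $\mathcal U$ saturates a theory that is not low, then $\mathcal U$ is flexible (see [6, §8]). Hence, for each nonstandard $d$, every small set lies in an internal set of size at most $d$.

(c) If $B$ is a complete ccc Boolean algebra with $|B|\le2^\lambda$, there is a surjective homomorphism $\Phi:\mathcal P(\lambda)\to B$ such that $D=\Phi^{-1}(1)$ is a regular $\lambda^+$-good filter [6, Existence Theorem].

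Here *good* means that every decreasing map $[\lambda]^{<\omega}\to D$ has a multiplicative refinement in $D$. If $U$ is an ultrafilter on $B$, its *pullback* $\mathcal U=\Phi^{-1}(U)$ is a regular ultrafilter on $\lambda$.

**Lemma 2.3.** In this situation:

(a) Let $A_t\subseteq\lambda$ for $t\in[\lambda]^{<\omega}$, with $A_\emptyset=\lambda$. Suppose $b_\alpha\in U$ and $\bigwedge_{\alpha\in t}b_\alpha\le\Phi(A_t)$ for all $t$. Then there are finite sets $t(\xi)$ with $\xi\in A_{t(\xi)}$ for all $\xi$, and $\{\xi:\alpha\in t(\xi)\}\in\mathcal U$ for all $\alpha$.

(b) For every countable partition of unity $(e_n)$ in $B$, there is a function $f$ on $\lambda$ with $\Phi[f=n]=e_n$. For any such $f$ and any sets $A_n$,
$$\Phi\{\xi:\xi\in A_{f(\xi)}\}=\bigvee_n\bigl(e_n\wedge\Phi(A_n)\bigr).$$

*Proof.* (a) Choose $W_\alpha$ with $\Phi(W_\alpha)=b_\alpha$. The sets
$$C_t=\bigcap_{u\subseteq t}\Bigl(A_u\cup\bigl(\lambda\setminus\bigcap_{\alpha\in u}W_\alpha\bigr)\Bigr)$$
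belong to $D$. Take a multiplicative refinement $(C'_t)$ and a regularizing family $(R_\alpha)$ in $D$. Put $t(\xi)=\{\alpha:\xi\in W_\alpha\cap C'_{\{\alpha\}}\cap R_\alpha\}$.

(b) Choose disjoint preimages of the $e_n$. The remainder has image $0$, so add it to one piece. The displayed equation holds because it holds after meeting with each $e_n$. ∎

We write $\bigoplus_n T_n$ for the theory of a finite or countable disjoint union, with the parts named. This operation preserves lowness and supersimplicity. A regular ultrafilter saturates the sum exactly when it saturates every summand. For an infinite sum, the points of the ultrapower outside all the parts form a pure set, which has size greater than $\lambda$ by regularity.

## 3. Theories from templates

A *template* consists of compact metrizable zero-dimensional spaces $K,L$ and a closed set $E\subseteq2^\omega\times K\times L$, with every section $E_z$ nonempty. We require that for each $k$ and each clopen $D\subseteq K$, the set
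$$\{(z,q_1,\dots,q_k):\exists p\in D\ \forall i\ E(z,p,q_i)\}\tag{1}$$
is clopen, and likewise with $K$ and $L$ interchanged.

Let $C\subseteq2^\omega$ be nonempty and closed. A model of $T(E,C)$ has three parts $O,P,Q$, a map $P\cup Q\to O$ with fibres $P_o\cup Q_o$, and an edge relation between $P$ and $Q$. The three parts carry unary predicates for the clopen subsets of $2^\omega$, $K$ and $L$ respectively. The axioms are as follows.

1. The predicates respect the Boolean operations. Thus each element $a$ has a *colour* $\mathrm{col}(a)$ in the corresponding space.
2. The predicate for a clopen $D\subseteq2^\omega$ is infinite if $D$ meets $C$, and empty otherwise.
3. If $x\in P$ and $y\in Q$ are adjacent, they lie over the same $o$, and $E(\mathrm{col}(o),\mathrm{col}(x),\mathrm{col}(y))$ holds.
4. Let $H_0,H_1\subseteq Q_o$ be finite and disjoint, and let $D\subseteq K$ be clopen. Suppose some $p\in D$ satisfies $E(\mathrm{col}(o),p,\mathrm{col}(y))$ for all $y\in H_1$. Then infinitely many $x\in P_o$ with colour in $D$ are adjacent to all of $H_1$ and none of $H_0$. The same holds with the two sides interchanged.

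Axiom 3 is a universal scheme because $E$ is closed. Axiom 4 is a first-order scheme because the sets (1) are clopen.

Call a model *rich* if every $z\in C$ is the colour of infinitely many points of $O$, and axiom 4 holds with singletons in place of $D$. Every structure satisfying the universal axioms extends to a rich model, by repeatedly adding witnesses. Every $\omega$-saturated model is rich. Isomorphisms between finite substructures of rich models form a back-and-forth system. Hence $T(E,C)$ is complete and eliminates quantifiers.

**Lemma 3.1.** $T(E,C)$ is unstable, supersimple and low.

*Proof.* If $z\in C$ and $E(z,p,q)$ holds, then in a rich model the points of colours $p$ and $q$ over a point of colour $z$ form a random bipartite graph. So the theory is unstable.

A finite tuple $a$ generates a substructure $\langle a\rangle$ of size at most $2|a|$. Let $(B_i)$ be an indiscernible sequence of enumerated substructures. The $B_i$ are pairwise disjoint outside their common constant part.

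Suppose $\langle a\rangle$ meets some $B_j$ only in the constant part. Attach one new copy of $\langle a\rangle\setminus B_j$ to every $B_i$ in the way it is attached to $B_j$. The result satisfies the universal axioms. By quantifier elimination there is $a'$ with $a'B_i\equiv aB_j$ for all $i$.

It follows that, for any substructure $B$, the type $\mathrm{tp}(a/B)$ does not divide over the finite set $\langle a\rangle\cap B$. This gives supersimplicity. If $a$ satisfies $\varphi(x,b_i)$ for $2|x|+1$ terms of an indiscernible sequence, then the previous paragraph applies to one of the corresponding $\langle b_j\rangle$. So $\{\varphi(x,b_i):i<\omega\}$ is consistent, which gives lowness. ∎

Say that $\mathcal U$ has *left lifting* if the following holds:

> Whenever $z\in{}^*C$, $A\subseteq{}^*L$ is small, and $p\in K$ satisfies $E(\mathrm{st}\,z,p,\mathrm{st}\,q)$ for all $q\in A$, there is $p'\in{}^*K$ with $\mathrm{st}\,p'=p$ and ${}^*E(z,p',q)$ for all $q\in A$.

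*Right lifting* is the same with $K$ and $L$ interchanged.

**Lemma 3.2.** $\mathcal U$ saturates $T(E,C)$ if and only if it has Sep and both lifting properties.

*Proof.* Let $M$ be rich. An element $a\in{}^*M$ has an internal colour ${}^*\mathrm{col}(a)$, whose standard part is its colour.

Suppose ${}^*M$ is $\lambda^+$-saturated. Sep follows from instability. Given $z,A,p$, choose $o$ of internal colour $z$, and points $y_q\in Q_o$ of internal colour $q$ for $q\in A$. By axiom 4 and saturation, some $x\in P_o$ of colour $p$ is adjacent to all the $y_q$. Its internal colour is the required $p'$. Right lifting is symmetric.

Conversely, consider a nonalgebraic 1-type over a small substructure $A$, and choose a hyperfinite $H\supseteq A$. By transfer of richness, $O\setminus H$ contains points of every colour in $C$. This handles types in $O$, and lets us supply a new base point when necessary.

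By symmetry, we may now assume that the type describes a new $x\in P_o$ of colour $p$, whose set of neighbours in $A$ is $A_1$. Left lifting gives $p'$ with standard part $p$ such that
$${}^*E({}^*\mathrm{col}(o),p',{}^*\mathrm{col}(y))\tag{2}$$
holds for all $y\in A_1$. By Sep, choose an internal $H_1\subseteq H\cap Q_o$ with $H_1\cap A=A_1$. Remove from $H_1$ the points failing (2). Transfer of richness gives $x\in P_o\setminus H$ of internal colour $p'$ whose set of neighbours in $H$ is $H_1$. This $x$ realizes the type. ∎

Both of our templates use integer sequences with $l<n_l<N_l$. Given these, put $\sigma_l=\sum_{j<l}N_j$. Let $\mathcal S_l$ be the set of subsets of $\{1,\dots,N_l\}$ of size at most $n_l$. Elements of $\mathcal S=\prod_l\mathcal S_l$ are called *slaloms*.

## 4. Proof of Theorem A

### 4.1. A Ramsey property of low theories

We use three standard facts about countable simple theories [4, 16]:

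- Forking equals dividing.
- Every type does not fork over some countable subset of its domain.
- If $\varphi(x,b_0)$ does not fork over $c$ and $(b_i)$ is $c$-indiscernible, then $\{\varphi(x,b_i):i<\omega\}$ does not fork over $c$.

Call $\psi(y,z)$ a *certificate* for $\varphi(x,y)$ if, in every model, $\psi(b,c)$ implies that $\varphi(x,b)$ does not fork over $c$. In particular, $\psi$ implies $\exists x\,\varphi$. Certificates are closed under disjunction and under adding dummy variables to $z$.

**Lemma 4.1.** Let $T$ be low.

(a) If $\varphi(x,b)$ does not fork over a nonempty set $A$, then $\psi(b,c)$ holds for some certificate $\psi$ and some tuple $c$ from $A$.

(b) Let $\psi$ be a certificate for $\varphi$. For each $k\ge1$ there are an integer $g=g_{\varphi,\psi}(k)$ and a certificate $\psi_k$ for $\bigwedge_{i=1}^k\varphi(x,y_i)$ such that
$$T\vdash\ \bigwedge_{i<g}\psi(y_i,z)\ \to\bigvee_{i_1<\dots<i_k<g}\psi_k(y_{i_1},\dots,y_{i_k},z).$$

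*Proof.* (a) Let the variables $\bar z$ correspond to an enumeration of $A$, and let $k$ witness lowness for $\varphi$. Then $\varphi(x,y)$ divides over $\bar z$ exactly when some $\bar z$-indiscernible sequence starting with $y$ makes $\varphi$ $k$-inconsistent. This is a type-definable condition on $(y,\bar z)$.

Some formula $\psi(y,z)\in\mathrm{tp}(b,A)$ therefore implies its negation, where $z$ is a nonempty finite part of $\bar z$. Any value of $z$ extends to a value of $\bar z$ by repeating an entry. So $\psi$ is a certificate.

(b) Otherwise, compactness and Ramsey's theorem give $c$ and a $c$-indiscernible sequence $(b_i)$ such that every $\psi(b_i,c)$ holds, but $(b_1,\dots,b_k,c)$ satisfies no certificate for the conjunction. However, $\bigwedge_{i=1}^k\varphi(x,b_i)$ does not fork over $c$. This contradicts (a). ∎

### 4.2. The theories

Fix a low theory $T$. Choose $g:\omega\to\omega$ with $g(k)\ge k$ that eventually dominates each of the countably many functions $g_{\varphi,\psi}$ of $T$ and of $T_{rg}$. Define recursively
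$$n_l=(l+1)2^{\sigma_l},\qquad m_{l,0}=n_l+1,\qquad m_{l,i+1}=2^{\sigma_l}g(m_{l,i}),\qquad N_l=m_{l,l}.$$

Let $\mathcal R_0=\prod_l\{0,\dots,N_l\}$. A slalom $S$ *captures* $r\in\mathcal R_0$ on $X$ if $r(l)\in S_l\cup\{0\}$ for all $l\in X$. Let $E_X(z,S,r)$ say this; the variable $z$ plays no role.

This is a template with $K=\mathcal S$ and $L=\mathcal R_0$. Indeed, any $k$ sequences can be captured at all levels $l\ge k$, and the value $0$ is allowed by every slalom. So the sets (1) and their duals depend on finitely many levels. Put
$$T^X=T\oplus T(E_X,\{0^\omega\}).$$
This theory is low and lies above $T$. Consider the following property of $\mathcal U$.

> $\mathrm{Cap}_X$: every small $A\subseteq{}^*\mathcal R_0$ whose members vanish at all standard levels is captured on ${}^*X$ by a single $S\in{}^*\mathcal S$.

**Lemma 4.2.** $\mathcal U$ saturates $T^X$ if and only if it saturates $T$ and has Sep and $\mathrm{Cap}_X$.

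*Proof.* Assume Sep; we check the lifting properties in Lemma 3.2. Right lifting always holds. Given a small set $A$ of internal slaloms and a suitable standard $r$, take a nonstandard $d$ below which the members of $A$ agree with their standard parts. Use ${}^*r$ below $d$ and $0$ from $d$ on.

Left lifting clearly implies $\mathrm{Cap}_X$. Conversely, suppose a standard $S^0$ captures the standard parts of the members of a small set $A$. Choose $d$ in the same way, and replace all values below $d$ by $0$. Apply $\mathrm{Cap}_X$ to get $S$. Use ${}^*S^0$ below $d$ and $S$ from $d$ on. ∎

If $X\setminus Y$ is finite, then $\mathrm{Cap}_Y$ implies $\mathrm{Cap}_X$. Hence $T^X\trianglelefteq T^Y$.

Next suppose $\mathcal U$ saturates a theory that is not low. It has Sep and is flexible. Given $A$ as in $\mathrm{Cap}_X$, take a nonstandard $d$ below which all its members vanish, and an internal $H\supseteq A$ of size at most $d$. Put $S_l=\emptyset$ for $l<d$ and $S_l=\{r(l):r\in H\}\setminus\{0\}$ for $l\ge d$. This proves $\mathrm{Cap}_X$, and with it Theorem A(2).

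For the rest of this section, assume that $Z=X\setminus Y$ is infinite. We construct a regular ultrafilter on $\omega_1$ that saturates $T^Y$ and fails $\mathrm{Cap}_X$.

### 4.3. A chain condition

An indexed family of conditions in a poset has *cost $c$ from $l_0$* if the following holds whenever $l\in Z$, $l\ge l_0$ and $i+c\le l$:

> Among any $m_{l,i+c}$ indices there are $m_{l,i}$ whose conditions have a common lower bound.

The family has *finite cost* if this holds for some $c$ and $l_0$. A poset is *cheap* if it is a union of countably many pieces, each having a threshold $l_0$ from which every family in that piece has cost $1$.

**Lemma 4.3.** In a finite support iteration of cheap posets, every $\omega_1$-indexed family has an uncountable subfamily of finite cost. In particular, the iteration is ccc.

*Proof.* We induct on the length. At a successor, consider conditions $(p_\alpha,\dot q_\alpha)$. Strengthen $p_\alpha$ to decide a piece containing $\dot q_\alpha$ and its threshold. Thin out so that these decisions agree and $(p_\alpha)$ has some cost $c$.

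For large $l\in Z$, among $m_{l,i+c+1}$ indices we find $m_{l,i+1}$ whose first coordinates have a lower bound. Extend that bound to decide $m_{l,i}$ of them whose second coordinates have a lower bound. Thus the pairs have cost $c+1$.

At a limit, thin out so that the supports form a $\Delta$-system with root contained in some earlier $\gamma$. Apply the induction hypothesis to the restrictions to $\gamma$. The remaining parts have disjoint supports, so they can be appended to any lower bound of those restrictions. ∎

### 4.4. The construction

Let $\theta=2^{\aleph_1}$. Let $\mathbb P_0$ add Cohen generic elements $\rho_\alpha\in\mathcal R_0$, for $\alpha<\omega_1$. We follow it by a finite support iteration of cheap posets of length $\theta$.

Write $B_i$ for the Boolean completion at stage $i$. We also build increasing ultrafilters $U_i$ on $B_i$. Choose $U_0$ to contain every $\|\rho_\alpha(l)=0\|$. At limits, take any ultrafilter extending the earlier ones.

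At stage $i$ we treat a task of one of two kinds. Each task gives a name $\dot{\mathbb Q}$ for a set of finite subsets of $\omega_1$, ordered by reverse inclusion.

**Type tasks.** Such a task consists of the following data:

- a homomorphism $h$ into $B_i$ from the Lindenbaum algebra of $T$, or of $T_{rg}$, in variables $(y_\alpha)_{\alpha<\omega_1}$;
- formulas $(\varphi_\alpha(x,\bar y))_{\alpha<\omega_1}$ jointly consistent with the complete type $h^{-1}(U_i)$.

Realize $h^{-1}(U_i)$ by $\bar a$. Choose a nonempty countable $I\subseteq\omega_1$ such that $\{\varphi_\alpha(x,\bar a):\alpha<\omega_1\}$ does not fork over $a_I$. Write $\varphi_t=\bigwedge_{\alpha\in t}\varphi_\alpha$.

Put $t$ into $\mathbb Q$ if there are a formula $\varphi$, a certificate $\psi$ for it, and finite tuples $w$ from $\omega_1$ and $v$ from $I$ such that:

- $\varphi_t$ is equivalent to $\varphi(x,y_w)$;
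- $h(\psi(y_w,y_v))$ lies in the generic filter.

Lemma 4.1(a) gives $\|t\in\dot{\mathbb Q}\|\in U_i$ for every finite $t$. The triples $(\varphi,\psi,v)$ determine countably many pieces covering $\mathbb Q$. By Lemma 4.1(b), among any $g_{\varphi,\psi}(k)$ members of a piece there are $k$ whose union is in $\mathbb Q$. Since $m_{l,i}>l$ and $g$ eventually dominates $g_{\varphi,\psi}$, the poset is cheap.

**Slalom tasks.** Such a task consists of names $\dot r_\alpha\in\mathcal R_0$, for $\alpha<\omega_1$, with every $\|\dot r_\alpha(l)=0\|$ in $U_i$. The names are specified by the values $\|\dot r_\alpha(l)=v\|$. Put
$$v_l(t)=\{r_\alpha(l):\alpha\in t\}\setminus\{0\},\qquad \mathbb Q=\{t:\ |v_l(t)|\le n_l\text{ for all }l\in Y\}.$$
Only levels below $|t|$ can violate this condition, so again $\|t\in\dot{\mathbb Q}\|\in U_i$.

To see that $\mathbb Q$ is cheap, consider the piece $|t|=s$ and a level $l\in Z$ with $l\ge s$. Among any $m_{l,i+1}$ members, where $i<l$, there are $m_{l,i}$ with the same sequence $(v_j(t))_{j<l}$. Their union satisfies the condition below $l$. There is no condition at $l$, since $l\notin Y$. At levels $j>l$ the union has at most $sN_l\le n_j$ values. So it belongs to $\mathbb Q$.

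**Treating a task.** Force with $\dot{\mathbb Q}$, and let $b_\alpha\in B_{i+1}$ say that $\alpha$ lies in a member of the generic filter. Since every $\|t\in\dot{\mathbb Q}\|$ is in $U_i$, the family $U_i\cup\{b_\alpha:\alpha<\omega_1\}$ has the finite intersection property. Extend it to $U_{i+1}$. In the two cases respectively, we have
$$\bigwedge_{\alpha\in t}b_\alpha\le h(\exists x\,\varphi_t),\qquad\qquad \bigwedge_{\alpha\in t}b_\alpha\le\|t\in\dot{\mathbb Q}\|.\tag{3}$$

The final algebra $B=B_\theta=\bigcup_{i<\theta}B_i$ is ccc and has size at most $\theta$. Since $\theta^{\aleph_1}=\theta$ and $\mathrm{cf}\,\theta>\omega_1$, the usual bookkeeping treats every task over $(B,U_\theta)$. Let $\mathcal U$ be a pullback of $U_\theta$ to $\omega_1$.

### 4.5. Verification

A type over $\aleph_1$ parameters $\bar a$ in an ultrapower of a model of $T$ or $T_{rg}$ gives a type task, with $h(\chi)=\Phi[\chi(\bar a)]$. By (3), Lemma 2.3(a) applies to $A_t=[\exists x\,\varphi_t(x,\bar a)]$. Choosing a solution of $\varphi_{t(\xi)}$ at each index $\xi$ realizes the type. Thus $\mathcal U$ saturates $T$ and $T_{rg}$.

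Similarly, functions $f_\alpha$ representing an instance of $\mathrm{Cap}_Y$ give a slalom task, with $\|\dot r_\alpha(l)=v\|=\Phi[f_\alpha(l)=v]$. Let $A_t$ be the set of indices at which one slalom captures all $f_\alpha$, $\alpha\in t$, on $Y$. This depends on finitely many levels, so $\Phi(A_t)=\|t\in\dot{\mathbb Q}\|$. Lemma 2.3(a) gives $\mathrm{Cap}_Y$. Hence $\mathcal U$ saturates $T^Y$.

Finally, use Lemma 2.3(b) at each level to choose $f_\alpha$ with $\Phi[f_\alpha(l)=v]=\|\rho_\alpha(l)=v\|$. If $\mathrm{Cap}_X$ held, there would be $S$ such that each
$$b_\alpha=\Phi[S\text{ captures }f_\alpha\text{ on }X]$$
is nonzero. Whenever $l\in X$, $w$ is finite with $|w|>n_l$, and the $v_\alpha$ for $\alpha\in w$ are distinct and nonzero, we have
$$\bigwedge_{\alpha\in w}\bigl(b_\alpha\wedge\|\rho_\alpha(l)=v_\alpha\|\bigr)=0.\tag{4}$$

Write the whole forcing as $\mathbb P_0*\dot{\mathbb P}'$, and choose $(p_\alpha,\dot p'_\alpha)\le b_\alpha$. By ccc, some $\mathbb P_0$-generic $G$ contains $p_\alpha$ for uncountably many $\alpha$. In $V[G]$, Lemma 4.3 gives an uncountable set $W$ of these indices on which $(p'_\alpha)$ has some finite cost $c$.

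The set $\{\rho_\alpha:\alpha\in W\}$ is somewhere dense. Indeed, a closed nowhere dense set is coded using countably many of the Cohen reals, and misses all the others. So at every sufficiently large level $l\in Z$ we can choose $N_l=m_{l,l}$ indices in $W$ with distinct nonzero values $\rho_\alpha(l)$. Among them are $m_{l,l-c}>n_l$ whose conditions $p'_\alpha$ have a common lower bound. This contradicts (4), and proves Theorem A. ∎

## 5. The theories $T_F$ and their collapse

From now on, use the sequences defined by
$$h_l=4^{l\sigma_l}+1,\qquad n_l=h_l^{\,l+1},\qquad N_l=2^{\sigma_l+l+1}n_l.$$
Let $\mathcal R=\prod_l\{1,\dots,N_l\}$. A slalom $S$ *hits* $r\in\mathcal R$ at $l$ if $r(l)\in S_l$.

Number the finite binary strings in length-lexicographic order. For $z\in2^\omega$, let $X_z\subseteq\omega$ consist of the numbers of the initial segments of $z$. These sets are infinite and pairwise almost disjoint.

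Let $K=\mathcal S$ and $L=(\omega\cup\{\infty\})\times\mathcal R$, where the first factor is the one-point compactification. Define
$$E(z,S,(d,r))\iff d=\infty,\ \text{ or }S\text{ hits }r\text{ at some }l\in X_z\cap d.$$

This is a closed set, and we check that it is a template. Suppose $D\subseteq\mathcal S$ depends on the levels below $m$, where $m\ge k$. In (1) we may choose $S$ to hit all $k$ sequences at every level $l\ge m$. Choose $m'$ such that every $X_z$ meets $[m,m')$. Membership in (1) then depends only on $X_z\cap m'$, the $r_i{\restriction}m$ and the $\min(d_i,m')$.

For the dual condition, let $D\subseteq L$ be clopen. If $D$ contains a point with $d=\infty$, the dual set is the whole space. Otherwise $d$ is bounded on $D$, and only finitely many coordinates matter.

For a nonempty $F_\sigma$ set $F$, write $F=\bigcup_nC_n$ with the $C_n$ nonempty and closed, and put $T_F=\bigoplus_nT(E,C_n)$. If $F$ is closed, use the single summand $T(E,F)$. Put $T_\emptyset=T_{rg}$. For infinite $X\subseteq\omega$, consider the following property of $\mathcal U$.

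> $\mathrm{Hit}_X$: for every nonstandard integer $d$ and every small $A\subseteq\mathcal R$, there is $S\in{}^*\mathcal S$, empty at all standard levels, that hits each ${}^*r$, $r\in A$, at some level in ${}^*X\cap d$.

**Lemma 5.1.** $\mathcal U$ saturates $T_F$ if and only if it has Sep and $\mathrm{Hit}_{X_z}$ for every $z\in F$.

*Proof.* It suffices to treat $T(E,C)$, assuming Sep. Right lifting holds by using the given standard point $(d,r)$ itself. Left lifting implies $\mathrm{Hit}_{X_z}$ for $z\in C$: apply it to the pairs $(d,{}^*r)$ and the empty slalom.

Conversely, let $z\in{}^*C$, pairs $(d_\alpha,r_\alpha)$ and a standard slalom $S^0$ be an instance of left lifting. Pairs with $d_\alpha$ standard finite, or equal to $\infty$, are satisfied by every slalom with standard part $S^0$. Discard them.

Put $z_0=\mathrm{st}\,z\in C$. By Lemma 2.1 and overspill, there is a nonstandard $d$ below all remaining $d_\alpha$ such that, below $d$, the set $X_z$ agrees with ${}^*X_{z_0}$ and each $r_\alpha$ agrees with ${}^*(\mathrm{st}\,r_\alpha)$.

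Apply $\mathrm{Hit}_{X_{z_0}}$ to $d$ and the sequences $\mathrm{st}\,r_\alpha$. The resulting slalom is empty below some nonstandard level. Replace that empty initial part by ${}^*S^0$. This is the required lift. ∎

The criterion mentions only standard points $z$, so it does not depend on the decomposition of $F$. Theorem B(1) follows.

**Proof of Theorem B(3).** Assume there are no nowhere dense ultrafilters. We show that Sep implies $\mathrm{Hit}_X$ for every infinite $X$.

A nonstandard integer $d$ determines the nonprincipal ultrafilter $\{W\subseteq\omega:d\in{}^*W\}$. Hence there is $f:\omega\to2^\omega$ such that ${}^*f(d)\notin{}^*N$ for every nowhere dense $N$.

Let $y=\mathrm{st}\,{}^*f(d)$. Let $u(n)$ be the first place where $f(n)$ differs from $y$, or $0$ if there is none. Since ${}^*f(d)\ne{}^*y$, the integer $e={}^*u(d)$ is nonstandard. We claim that
$${}^*v(e)<d\quad\text{for every }v:\omega\to\omega.\tag{5}$$
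Otherwise $d\in{}^*W$, where $W=\{n:n\le v(u(n))\}$. The function $u$ is finite-to-one on $W$. So $(f(n))_{n\in W}$ converges to $y$ and has nowhere dense range, a contradiction.

The space $\mathcal S$ is homeomorphic to $2^\omega$. Applying the hypothesis to $e$, choose $f':\omega\to\mathcal S$ such that $S={}^*f'(e)$ lies in ${}^*O$ for every dense open $O\subseteq\mathcal S$.

Fix $r\in\mathcal R$ and $k<\omega$. The slaloms that hit $r$ somewhere in $X\setminus k$ form a dense open set. So $S$ hits ${}^*r$ in ${}^*X\setminus k$. The first such level is a standard function of $e$, and is therefore below $d$ by (5). By overspill, $S$ hits ${}^*r$ at a nonstandard level $l_r\in{}^*X\cap d$.

Given a small $A\subseteq\mathcal R$, take a nonstandard lower bound for $\{l_r:r\in A\}$, and make $S$ empty below it. This proves $\mathrm{Hit}_X$. ∎

## 6. Separating the theories $T_F$

**Theorem 6.1.** Assume (H), and let $X\subseteq\omega$ be infinite and coinfinite. There is a regular ultrafilter on $\lambda=\mathfrak c$ that has Sep, has $\mathrm{Hit}_Y$ for every infinite $Y$ disjoint from $X$, and fails $\mathrm{Hit}_X$.

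This implies Theorem B(2). Given $z\in F\setminus F'$, take $X=X_z$. For each $z'\in F'$ the set $X_{z'}\setminus X$ is infinite, and $\mathrm{Hit}_Y$ persists when $Y$ is enlarged. By Lemma 5.1, the ultrafilter saturates $T_{F'}$ but not $T_F$.

We build the ultrafilter on a measure algebra. The invariant concerns averages of slaloms, so that it is preserved by conditional expectation.

### 6.1. Tame states

Give $\mathcal R$ the product of the uniform measures. By (H), there is $\Lambda\subseteq\mathcal R$ of size $\lambda$ that meets every null set in fewer than $\lambda$ points. To obtain it, list the Borel null sets, and choose the $\alpha$-th point outside the first $\alpha$ of them and different from all earlier points.

A *weight* is an array $\pi(l,v)\in[0,1]$, for $l\in X$ and $1\le v\le N_l$, such that $\sum_v\pi(l,v)\le n_l$ for each $l$. With $l$ ranging over $X$, put
$$\pi_{\ge k}[r]=\sum_{l\ge k}\pi(l,r(l)),\qquad \pi[r]=\pi_{\ge0}[r],\qquad |\pi|_{<k}=\sum_{l<k}\sum_v\pi(l,v).$$
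Every weight satisfies
$$\int\pi(l,r(l))\,dr\le n_l/N_l=2^{-\sigma_l-l-1}.\tag{6}$$
In particular, $\pi[r]<\infty$ for almost every $r$.

Give the countable set $J=\{(j,s):j<\omega,\ s\in\mathcal S_j\}$ a probability measure of full support, and give $\{0,1\}^\lambda$ the fair coin measure. Take the product of $\lambda^+$ copies of $J\times\{0,1\}^\lambda$. Let $B_i$ be the measure algebra of the first $i$ copies.

A *random weight over $B_i$* is a weight-valued random variable measurable with respect to these copies, taken modulo null sets. Events and random weights depend on countably many coordinates. Thus, for $i<\lambda^+$, there are at most $\lambda$ of either over $B_i$.

A *state* on $B_i$ is a finitely additive probability measure. We identify it with the corresponding positive functional on $L^\infty(B_i)$, and regard ultrafilters as two-valued states. A state $\nu$ is **tame** if, for each random weight $\pi$ over $B_i$,
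$$\lim_{k\to\infty}\nu\bigl(\min(1,\pi_{\ge k}[r])\bigr)=0$$
for all but fewer than $\lambda$ points $r\in\Lambda$. By (6), the unique state on $B_0$ is tame.

**Lemma 6.2.** Let $U$ be a tame ultrafilter on $B_i$, let $i<i'<\lambda^+$, and let $e\in B_{i'}$ be a nonzero event independent of $B_i$. For bounded $f$, put
$$\bar f=\mathbb E(f1_e\mid B_i)/\Pr(e),\qquad \nu(f)=U(\bar f).$$
Then $\nu$ is a tame state on $B_{i'}$ extending $U$, and $\nu(e)=1$.

*Proof.* The map $f\mapsto\bar f$ is positive, fixes $L^\infty(B_i)$, and sends $1_e$ to $1$. Applied coordinatewise to a random weight $\pi$, it gives a random weight $\bar\pi$ over $B_i$. By monotone convergence,
$$\overline{\min(1,\pi_{\ge k}[r])}\le\min(1,\bar\pi_{\ge k}[r]).$$
Now use the tameness of $U$. ∎

### 6.2. From states to ultrafilters

For $Z\subseteq\mathcal S_j$, let $\tau(Z)$ be the least size of a subset of $\{1,\dots,N_j\}$ contained in no member of $Z$. The function $\tau$ is monotone and subadditive, with $\tau(\emptyset)=0$ and $\tau(\mathcal S_j)=n_j+1$.

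Fix an infinite $Y$ disjoint from $X$, and let $J_Y=\{(j,s)\in J:j\in Y\}$. Call $W\subseteq J_Y$ *large* if for every $k$ there is $j\in Y$ with $j\ge k$ and
$$\tau\{s:(j,s)\in W\}\ge h_j^{\,k}.$$
The set $J_Y$ is large. Since $\tau$ is subadditive and $h_j\ge2$, the sets that are not large form an ideal.

**Lemma 6.3.** Let $i<\lambda^+$, and let $\nu_{j,s}$, for $(j,s)\in J_Y$, be tame states on $B_i$. Let $(b_\alpha)_{\alpha\in I}$ be a possibly empty family in $B_i$ that is independent, with all probabilities $1/2$, under every $\nu_{j,s}$. Then there is a tame ultrafilter on $B_i$ that contains:

- every $b_\alpha$;
- every $a$ for which $\{(j,s):\nu_{j,s}(a)<1\}$ is not large.

*Proof.* Write $b_t=\bigwedge_{\alpha\in t}b_\alpha$. Let $\mathcal H$ consist of those $a\in B_i$ such that
$$\{(j,s):\nu_{j,s}(a\wedge b_t)>0\}$$
is large for every finite $t\subseteq I$. The complement of $\mathcal H$ is a proper ideal. Any ultrafilter contained in $\mathcal H$ contains the listed elements, since their complements are not in $\mathcal H$. It remains to find a tame one.

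Fix a large regular $\chi$. Call $\mathfrak M\prec H(\chi)$ *suitable* if it contains all the data above as elements, $|\mathfrak M|<\lambda$, and $\mathfrak M\cap\lambda\in\lambda$. Every element of $\mathfrak M$ of size less than $\lambda$ is then a subset of $\mathfrak M$.

**Claim.** Let $\mathfrak M$ be suitable. Let $a\in B_i$ and a random weight $\pi$ belong to $\mathfrak M$, and let $\varepsilon\in(0,1)$ be rational. Suppose that
$$a_k:=a\wedge[\,|\pi|_{<k}<\varepsilon\,]\in\mathcal H\quad\text{for all }k.$$
Then, for every finite $A\subseteq\Lambda\setminus\mathfrak M$,
$$a':=a\wedge\bigwedge_{r\in A}[\,\pi[r]<2\varepsilon\,]\in\mathcal H.$$

*Proof of the claim.* Fix a finite $t\subseteq I$. We must show that $\nu_{j,s}(a'\wedge b_t)>0$ on a large set. Replacing $a$ by $a\wedge b_{t\cap\mathfrak M}$ preserves the hypothesis. So we may assume that $t\cap\mathfrak M=\emptyset$.

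*Step 1: averaging.* Make the following sequence of choices inside $\mathfrak M$. For each $k$, choose $j_k\in Y$ with $j_k\ge k$, and $Z_k\subseteq\mathcal S_{j_k}$, such that $\tau(Z_k)\ge h_{j_k}^{k+1}$ and $\nu_{j_k,s}(a_k)>0$ for all $s\in Z_k$.

Let $\mu_{k,s}$ be $\nu_{j_k,s}$ conditioned on $a_k$. Define a non-random weight by
$$\pi^{k,s}(l,v)=\mu_{k,s}(\pi(l,v)).$$

There are at most $\sigma_{j_k}$ coordinates $(l,v)$ with $l<j_k$. Divide $[0,1]$ into $4^{j_k}$ equal intervals, and classify $s$ by the intervals containing these coordinates of $\pi^{k,s}$. There are fewer than $h_{j_k}$ classes. By subadditivity, we may shrink $Z_k$ to one class while keeping
$$\tau(Z_k)\ge h_{j_k}^{\,k}.\tag{7}$$

Put $u_k(r)=\max_{s\in Z_k}\pi^{k,s}_{\ge k}[r]$, and fix $s_k\in Z_k$. Since $j_k\notin X$,
$$u_k(r)\le\sum_{k\le l<j_k}\pi^{k,s_k}(l,r(l))+j_k4^{-j_k}+\sum_{l>j_k}\sum_{s\in Z_k}\pi^{k,s}(l,r(l)).$$
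For $l>j_k$ we have $|Z_k|\le2^{\sigma_l}$. So (6) gives $\int u_k(r)\,dr\le2^{1-k}$. Hence $u_k(r)\to0$ outside a null set. This null set belongs to $\mathfrak M$, so its intersection with $\Lambda$ is contained in $\mathfrak M$. Therefore $u_k(r)\to0$ for every $r\in A$.

*Step 2: tameness.* The exceptional set for $\pi$ and $\nu_{j_k,s}$ is also contained in $\mathfrak M$. Since $\mu_{k,s}$ is bounded by a constant multiple of $\nu_{j_k,s}$, each $r\in A$ satisfies
$$\lim_m\mu_{k,s}(\min(1,\pi_{\ge m}[r]))=0.$$
Splitting the sum $\pi_{\ge k}[r]$ at $m$ and letting $m\to\infty$, we get
$$\mu_{k,s}(\min(1,\pi_{\ge k}[r]))\le\pi^{k,s}_{\ge k}[r]\le u_k(r).$$
On $a_k$, the levels below $k$ contribute less than $\varepsilon$ to $\pi[r]$. Markov's inequality now gives
$$\mu_{k,s}(a')\ge1-\varepsilon^{-1}\sum_{r\in A}u_k(r)\qquad(s\in Z_k).\tag{8}$$

*Step 3: independence.* The functions $\gamma_w=\prod_{\alpha\in w}(2\cdot1_{b_\alpha}-1)$, for finite $w\subseteq I$, are orthonormal with respect to $\nu_{j_k,s}$. By Bessel's inequality, only countably many $w$ have $\nu_{j_k,s}(1_{a_k}\gamma_w)\ne0$. The set of these $w$ belongs to $\mathfrak M$, so each of them is contained in $\mathfrak M$. No nonempty subset of $t$ is among them. Expanding $1_{b_t}=2^{-|t|}\sum_{w\subseteq t}\gamma_w$ gives
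$$\mu_{k,s}(b_t)=2^{-|t|}.\tag{9}$$

By (8) and (9), $\nu_{j_k,s}(a'\wedge b_t)>0$ for all sufficiently large $k$ and all $s\in Z_k$. By (7), these pairs form a large set. This proves the claim.

Since $\lambda$ is regular, there is a continuous increasing chain $(\mathfrak M_\delta)_{\delta<\lambda}$ of suitable models whose union includes $B_i$, $\Lambda$ and all random weights over $B_i$. We build increasing ultrafilters $\Gamma_\delta\subseteq\mathcal H$ on $B_i\cap\mathfrak M_\delta$. Start with any such $\Gamma_0$, and take unions at limits.

Call a random weight $\pi\in\mathfrak M_\delta$ *vanishing* if $[\,|\pi|_{<k}<\varepsilon\,]\in\Gamma_\delta$ for all $k$ and all positive rational $\varepsilon$. Consider $\Gamma_\delta$ together with all the events
$$[\,\pi[r]<\varepsilon\,]\qquad(\pi\in\mathfrak M_\delta\text{ vanishing},\ r\in\Lambda\setminus\mathfrak M_\delta,\ \varepsilon>0\text{ rational}).$$
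Every finite meet from this family lies in $\mathcal H$. To see this, apply the claim to the average of the finitely many weights involved, with a sufficiently small $\varepsilon$. Extend the family to an ultrafilter contained in $\mathcal H$, and let $\Gamma_{\delta+1}$ be its trace on $\mathfrak M_{\delta+1}$.

Let $U=\bigcup_\delta\Gamma_\delta$. Suppose $\pi\in\mathfrak M_{\delta_0}$ satisfies $U(\pi(l,v))=0$ for all $l,v$. Then $\pi$ is vanishing at every stage from $\delta_0$ on. Each $r\in\Lambda\setminus\mathfrak M_{\delta_0}$ lies in $\mathfrak M_{\delta+1}\setminus\mathfrak M_\delta$ for some $\delta\ge\delta_0$. Hence $U(\min(1,\pi[r]))=0$.

For a general random weight $\pi$, define $\hat\pi=U(\pi)$ and $\pi'=\max(\pi-\hat\pi,0)$ coordinatewise. The previous paragraph applies to $\pi'$, and
$$\pi_{\ge k}[r]\le\pi'[r]+\hat\pi_{\ge k}[r].$$
By (6), the last term tends to $0$ for all but fewer than $\lambda$ points of $\Lambda$. So $U$ is tame. ∎

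### 6.3. Proof of Theorem 6.1

We build increasing tame ultrafilters $U_i$ on $B_i$, for $i<\lambda^+$.

**Limit stages.** At uncountable cofinality take the union, since every event and every random weight appears at an earlier stage.

At countable cofinality, choose an increasing sequence $(i_j)$ cofinal in $i$. Let $\nu_{j,s}$ be the extension of $U_{i_j}$ given by Lemma 6.2 with $e=1$. Apply Lemma 6.3 with $Y=\omega\setminus X$ and $I=\emptyset$. Each member of an earlier ultrafilter has $\nu_{j,s}$-measure $1$ for all sufficiently large $j$, so it belongs to the new ultrafilter.

**Successor stages.** At stage $i$ we are given an infinite $Y$ disjoint from $X$, and a *separation task*. This task consists of:

- a $B_i$-valued equivalence relation $(e_{\alpha\beta})_{\alpha,\beta<\lambda}$;
- a map $\eta:\lambda\to2$ such that $e_{\alpha\beta}\in U_i$ implies $\eta(\alpha)=\eta(\beta)$.

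The next factor of the probability space supplies a random pair $(\mathbf j_i,\mathbf s_i)\in J$ and independent fair events $(g_\beta)_{\beta<\lambda}$. Put
$$c_\alpha=\bigvee_{\beta<\lambda}\Bigl(g_\beta\wedge e_{\alpha\beta}\wedge\neg\bigvee_{\gamma<\beta}e_{\alpha\gamma}\Bigr).$$
Thus $c_\alpha$ reads the coin of the least index equivalent to $\alpha$. In particular, $c_\alpha$ and $c_\beta$ agree on $e_{\alpha\beta}$. Let $b_\alpha=c_\alpha$ if $\eta(\alpha)=1$, and $b_\alpha=\neg c_\alpha$ otherwise. Then
$$b_\alpha\wedge b_\beta\wedge e_{\alpha\beta}=0\quad\text{whenever }\eta(\alpha)\ne\eta(\beta).\tag{10}$$

For $(j,s)\in J_Y$, let $\nu_{j,s}$ extend $U_i$ as in Lemma 6.2, using the event $[(\mathbf j_i,\mathbf s_i)=(j,s)]$. Let $I$ be a set of representatives for the equivalence relation "$e_{\alpha\beta}\in U_i$".

For finite $t\subseteq I$, the event that the members of $t$ are pairwise inequivalent belongs to $U_i$. On that event they read distinct coins. Hence $(b_\alpha)_{\alpha\in I}$ is independent and fair under every $\nu_{j,s}$.

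Let $U_{i+1}$ be given by Lemma 6.3. It extends $U_i$ and contains $b_\alpha$ for $\alpha\in I$, and therefore for all $\alpha<\lambda$. It also contains the events
$$[\mathbf j_i\in Y\setminus k],\qquad [r(\mathbf j_i)\in\mathbf s_i],\qquad \bigvee_j\bigl([\mathbf j_i=j]\wedge a_j\bigr)\tag{11}$$
for all $k<\omega$, all $r\in\mathcal R$, and all sequences $(a_j)$ from $U_i$. The first has $\nu_{j,s}$-measure $1$ when $j\ge k$, and the third always does. For the second, note that $\tau\{s:r(j)\notin s\}\le1$.

**The final ultrafilter.** Put $B=\bigcup_iB_i$ and $U=\bigcup_iU_i$. The algebra $B$ is complete and ccc, of size $\lambda^+=2^\lambda$. There are only $\lambda^+$ separation tasks over $(B,U)$, and each appears at some stage. By bookkeeping, treat all of them, and use every infinite $Y\subseteq\omega\setminus X$ cofinally often. Let $\mathcal U$ be a pullback of $U$ to $\lambda$.

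*Sep holds.* Let functions $f_\alpha$, $\alpha<\lambda$, enumerate two disjoint small sets, with $\eta(\alpha)$ recording the set. The elements $e_{\alpha\beta}=\Phi[f_\alpha=f_\beta]$ give a separation task. Let $A_t$ be the set of indices at which $f_\alpha\ne f_\beta$ for all $\alpha,\beta\in t$ with $\eta(\alpha)\ne\eta(\beta)$. By (10), Lemma 2.3(a) applies. The sets
$$\{f_\alpha(\xi):\alpha\in t(\xi),\ \eta(\alpha)=1\}$$
represent an internal separating set.

*$\mathrm{Hit}_Y$ holds.* Given a nonstandard $d$, put $a_j=\Phi[d>j]\in U$. Choose a stage $i$ at which $Y$ is used and all the $a_j$ lie in $B_i$. By Lemma 2.3(b), lift $(\mathbf j_i,\mathbf s_i)$ to an element $(j,s)\in{}^*J$. By (11), $j$ is a nonstandard member of ${}^*Y\cap d$, and ${}^*r(j)\in s$ for every $r\in\mathcal R$. Use the slalom that equals $s$ at level $j$ and is empty elsewhere.

*$\mathrm{Hit}_X$ fails.* Let $d$ be a lift of $\mathbf j_0$; it is nonstandard by (11). Suppose $S:\lambda\to\mathcal S$ represents a witness to $\mathrm{Hit}_X$ for $d$ and $\Lambda$. We may assume that $S(\xi)$ is empty outside $X\cap d(\xi)$.

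Then $S$ takes finitely many values on each fibre of $d$. So the $\Phi$-images of the fibres of $S$ form a countable partition of unity. They define a random slalom, whose indicator array $\pi$ is a random weight over some $B_i$.

By Lemma 2.3(b), $U$ contains $[\,|\pi|_{<k}=0\,]$ for every $k$, and $[\,\pi[r]\ge1\,]$ for every $r\in\Lambda$. Hence $U_i(\min(1,\pi_{\ge k}[r]))=1$ for all $k$ and all $r\in\Lambda$. This contradicts tameness.

Theorem 6.1, and with it Theorem B, is proved. ∎

## 7. Proof of Corollary C

(1) Consider $T_{\{0^\omega\}}$ and $T_{\{1^\omega\}}$. The sequences and the clopen sets described in §5 are computable. So these complete theories are recursively axiomatized, and hence decidable.

In the constructible universe, Theorem B(2) makes them incomparable and strictly above $T_{rg}$. In Shelah's forcing extension with no nowhere dense ultrafilters, Theorem B(3) makes both equivalent to $T_{rg}$. The statement about $\Sigma^1_2$ and $\Pi^1_2$ formulas follows from Shoenfield absoluteness.

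(2) The theories $T(E,C)$ share one countable language. Each instance of their axioms depends on $C$ only through whether $C$ meets a given clopen set. By completeness, $C\mapsto T(E,C)$ is therefore continuous from the space of nonempty closed subsets of $2^\omega$ to the space of complete theories.

Let $F\subseteq2^\omega$ be countable and dense. Under (H), the preimage of $\{T:T\trianglelefteq T_F\}$ under this map is $\{C:C\subseteq F\}$. By Hurewicz's theorem, the latter set is complete coanalytic [2, §27]. So the set of theories below $T_F$ is not analytic, and neither is Keisler's order. ∎
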